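\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\def\e{\epsilon}
\def\T{\mathcal{T}}
\def\C{\mathcal{C}}
\def\I{\mathcal{I}}
\def\B{\mathcal{B}}
\def\PMF{\mathcal{PMF}}
\def\MF{\mathcal{MF}}
\def\MQ{\mathcal{MQ}}
\def\leb{\textup{Leb}}
\def\tw{\operatorname{tw}}
\def\m{\mathfrak{m}}
\def\PP{\mathbb{P}}
\newcommand{\cut}[2]{\lfloor #1 \rfloor_{#2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Exact word length asymptotics for Teichm\"uller geodesics\\ and the threshold for singularity of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics of mapping class group word length along a Lebesgue-typical Teichm\"uller ray: at time $t$ it is asymptotic to $c\,t\log t$ plus the contribution of the largest Dehn twist, where $c$ is an explicit combination of Siegel--Veech constants. The same constant gives the threshold for singularity of harmonic measure. If a non-elementary random walk has step distribution $\mu$ and Teichm\"uller drift $\ell\in(0,\infty]$, and $\liminf_{R\to\infty} R\,\mu\{|g|>R\}<c\,\ell$, then its harmonic measure is singular with respect to Lebesgue measure. No moment condition is assumed. The constant is optimal: we construct walks with absolutely continuous harmonic measure for which equality holds.
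\end{abstract}

\tableofcontents

\section{Introduction}

Continued fractions provide a model for what follows. Let $a_1,a_2,\dots$ be the coefficients of a Lebesgue-typical real number, and let $t$ be the logarithm of the denominator of its $n$-th convergent. The sum $a_1+\dots+a_n$ measures word length in $SL(2,\mathbb Z)$ along a geodesic of length about $t$ in the Teichm\"uller space of the torus. The ergodic theorem shows that this sum grows faster than $t$. A theorem of Diamond and Vaaler \cite{DV} gives the precise answer,
\[
a_1+\dots+a_n=\Big(\frac{12}{\pi^2}+o(1)\Big)\,t\log t+\max_{i\le n}a_i .
\]
The reason is that coefficients larger than $R$ occur at a rate of about $12/(\pi^2R)$ per unit time. A random walk whose limit points are Lebesgue-typical must produce large coefficients at the same rate, and one may guess that it has to produce each of them in a single step. We prove the analogues of the formula and of the guess for mapping class groups.

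\subsection{Word length along typical geodesics}

Let $S$ be an orientable surface of finite type whose Teichm\"uller space $\T$ has complex dimension at least two, and let $G=\textup{Mod}(S)$. Fix a finite generating set, with word metric $d_G$, and write $|g|=d_G(1,g)$. The relative metric $d_{rel}$ is obtained by adding to the generators the stabilizers of curves $\alpha_1,\dots,\alpha_s$ representing the $G$-orbits of essential simple closed curves.

Fix a basepoint $X_0\in\T$ and a probability measure $\leb$ in the Lebesgue class on $\PMF$. Almost every point of $\PMF$ is the limit of a unique geodesic ray $\gamma$ from $X_0$. We call $t$ a \emph{thick time} if the systole of $\gamma_t$ is at least a fixed, sufficiently small, constant. For such $t$, let $h_tX_0$ be an orbit point nearest to $\gamma_t$, and set
\[
\rho_t:=\frac{d_G(1,h_t)}{d_{rel}(1,h_t)} .
\]
Gadre, Maher and Tiozzo \cite{GMT} proved that $\rho_t\to\infty$ for $\leb$-almost every ray. They also proved that $\rho_t$ has a finite limit almost surely for the harmonic measure of a random walk with finite first moment in $d_G$. Such harmonic measures are therefore singular.

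To state the exact growth rate, let $\mathsf T_\alpha$ be the Dehn twist about $\alpha$, and let $d_\alpha$ be the projection distance to the annulus with core $\alpha$. Define
\[
\tau(\alpha):=\lim_{n\to\infty}\frac{|\mathsf T_\alpha^n|}{n}>0,\qquad
\tw(g):=\max_\alpha\ \tau(\alpha)\,d_\alpha(1,g),\qquad
c:=4\sum_{i=1}^s\tau(\alpha_i)\,c_{area}(\alpha_i).
\]
Here $c_{area}(\alpha_i)$ is the contribution of cylinders of the topological type of $\alpha_i$ to the area Siegel--Veech constant of the principal stratum (see Section \ref{s:cyl}). For the torus, $c_{area}=3/\pi^2$ gives the constant $12/\pi^2$ above.

\begin{theorem}\label{t:leb}
There is a constant $\ell_{rel}>0$ such that for $\leb$-almost every ray, as $t\to\infty$ through thick times,
\[
\frac{d_G(1,h_t)}{c\,t\log t+\tw(h_t)}\to1,\qquad \frac{d_{rel}(1,h_t)}{t}\to\ell_{rel},
\]
and
\[
\liminf\frac{\rho_t}{\log t}=\frac{c}{\ell_{rel}},\qquad \limsup\frac{\rho_t}{\log t}=\infty .
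\]
If $t^*$ denotes the last thick time in $[0,t]$, then $\rho_{t^*}/\log t\to c/\ell_{rel}$ in measure.
\end{theorem}

The closest earlier results are due to Gadre \cite{Ga2,Ga3}. He proved laws of Diamond--Vaaler type for cusp excursions and for twists in flat cylinders, with Siegel--Veech constants as limits, and he deduced a lower bound of order $t\log t$ for the word length. Passing from twists to word length by the Masur--Minsky distance formula loses a multiplicative constant. We avoid this loss by proving a distance formula which is asymptotically exact when the large twists are far apart in the curve complex.

\subsection{Singularity of harmonic measure}

We call a probability measure $\mu$ on $G$ \emph{non-elementary} if the semigroup generated by its support contains two pseudo-Anosov elements with disjoint fixed sets in $\PMF$. Let $w_n=g_1\cdots g_n$ be the random walk driven by $\mu$. Its \emph{harmonic measure} $\nu$ is the law of $\lim w_nX_0\in\PMF$, and its \emph{Teichm\"uller drift} is
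\[
\ell(\mu):=\lim_{n\to\infty}\tfrac1n\,\mathbb E\,d_\T(X_0,w_nX_0)\in(0,\infty].
\]

\begin{theorem}\label{t:tail}
Let $\mu$ be non-elementary, and suppose that $\nu$ is not singular with respect to $\leb$. Then
\[
\lim_{R\to\infty}R\,\mu\{\tw(g)>R\}=c\,\ell(\mu)
\qquad\text{and}\qquad
\liminf_{R\to\infty}R\,\mu\{|g|>R\}\ge c\,\ell(\mu).
\]
If moreover $\mu$ has finite moments of all orders in the Teichm\"uller metric, then $R\,\mu\{|g|>R\}\to c\,\ell(\mu)$.
\end{theorem}

The last case does occur.

\begin{theorem}\label{t:exist}
There is a non-elementary measure on $G$, with finite moments of all orders in the Teichm\"uller metric, whose harmonic measure is absolutely continuous with respect to $\leb$.
\end{theorem}

Together, the two theorems locate the threshold.

\begin{corollary}\label{c:main}
If $\mu$ is non-elementary and
\[
\liminf_{R\to\infty}R\,\mu\{|g|>R\}<c\,\ell(\mu),
\]
then $\nu$ is singular with respect to $\leb$. For every $S$ and every generating set, this fails if $c$ is replaced by a larger constant, or if equality is allowed.
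\end{corollary}

Singularity was conjectured by Kaimanovich and Masur \cite{KM}. It was proved for finite support by Gadre \cite{Ga1}, and for finite first word moment in \cite{GMT}; an antecedent for cusped Fuchsian groups is the work of Guivarc'h and Le Jan \cite{GL}. To our knowledge the hypothesis of \cite{GMT} has remained the weakest known; see the accounts in \cite{KZ,ER}. It implies $R\,\mu\{|g|>R\}\to0$. Corollary \ref{c:main} allows an infinite first moment, and it needs a tail bound only along a sequence of scales. Theorem \ref{t:tail} also gives singularity whenever $\tw$ is bounded on the support of $\mu$, however heavy the tails of $\mu$ are.

Absolutely continuous harmonic measures were first constructed by Eskin and Rafi \cite{ER}, in a project begun with Mirzakhani. They realize every regular measure in the Lebesgue class, with an exponential Teichm\"uller moment, so Theorem \ref{t:exist} follows from their preprint. Theorem \ref{t:tail} determines the word length tails of their walks. We include a short independent proof of Theorem \ref{t:exist}, which keeps the proof of optimality self-contained. It is short because the harmonic measure is allowed to have small support.

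\subsection{Outline of the paper}

Section \ref{s:prelim} collects the results we quote, and Section \ref{s:dist} contains the distance formula. We prove Theorem \ref{t:leb} in Section \ref{s:leb}, Theorem \ref{t:tail} in Section \ref{s:hit}, and Theorem \ref{t:exist} in Section \ref{s:exist}.

\subsection{Notation}

The letter $C$ denotes a constant which may change from line to line, while $c$ is always the constant defined above. We write $f\asymp g$ for equality up to additive and multiplicative constants. We set $\cut{x}{A}=x$ if $x\ge A$, and $\cut{x}{A}=0$ otherwise. Additive errors are absorbed by raising the threshold:
\begin{equation}\label{e:thr}
x\le y+b\quad\Longrightarrow\quad \cut{x}{A+2b}\le2\cut{y}{A}.
\end{equation}

\section{Preliminaries from Teichm\"uller theory}\label{s:prelim}

Sections \ref{s:proj} and \ref{s:flow} list the facts we need about subsurface projections and the geodesic flow. Section \ref{s:cyl} describes the twisting along a geodesic in terms of flat cylinders.

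\subsection{Subsurface projections}\label{s:proj}

Fix a complete clean marking $m_0$. For an essential subsurface $Y\subseteq S$, let $d_Y(g,h)$ be the diameter in the curve complex $\C(Y)$ of the union of the projections of $gm_0$ and $hm_0$. We name annuli by their cores. We also allow curves and markings as arguments of $d_Y$, and a point of $\T$ stands for its systole in $d_S$. There are constants $A_0>B$ with the following properties.

\begin{itemize}
\item[(P1)] \cite{MM1} The complex $\C(S)$ is hyperbolic, and the orbit map from $(G,d_{rel})$ is a quasi-isometry. The systole map $\T\to\C(S)$ is coarsely Lipschitz and takes geodesics to uniform unparameterized quasigeodesics.
\item[(P2)] \cite{MM2} For each $A\ge A_0$ we have $|g|\asymp\sum_Y\cut{d_Y(1,g)}{A}$.
\item[(P3)] \cite{MM2} If $Y\subsetneq Z$ and $d_Y(g,h)>B$, then every geodesic of $\C(Z)$ between the projections of $gm_0$ and $hm_0$ has a vertex which does not cut $Y$.
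\item[(P4)] \cite{Be} If $\alpha$ crosses $\partial Y$, then $\min\{d_Y(g,\alpha),d_\alpha(g,\partial Y)\}\le B$.
\item[(P5)] \cite[Theorem 1.1]{Ra} For each $A\ge A_0$,
\[
\sum_{Y\text{ non-annular}}\cut{d_Y(1,g)}{A}+\#\{\alpha: d_\alpha(1,g)\ge A\}\le C\,(d_\T(X_0,gX_0)+1).
\]
\end{itemize}
The function $\tau$ is constant on $G$-orbits, and positive by (P2). The function $\tw$ is symmetric and subadditive, and $\tw(g)\le C(|g|+1)$.

\subsection{The geodesic flow}\label{s:flow}

By Gardiner and Masur \cite{GM}, taking the vertical and horizontal foliations is a homeomorphism from the nonzero quadratic differentials to the open set of filling pairs $(\xi,\eta)\in\MF^2$. The area is $i(\xi,\eta)$, and the flow is $q_t=(e^t\xi,e^{-t}\eta)$. We write $\gamma_t\in\T$ for the surface underlying $q_t$, and call $[\xi]$ and $[\eta]$ the forward and backward endpoints.

Uniquely ergodic foliations, which we take to be minimal, have full Lebesgue measure \cite{Ma2}. If $\xi$ is uniquely ergodic, then $i(\xi,\zeta)=0$ only for multiples $\zeta$ of $\xi$, and any two geodesics with forward endpoint $[\xi]$ are asymptotic \cite{Ma1}.

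Let $\m$ be the Masur--Veech probability measure on the moduli space $\MQ$ of unit area differentials. It has full support, is $SL(2,\mathbb R)$-invariant, and is ergodic for the flow. In terms of endpoints and time, its lift lies in the class of $\leb\times\leb\times dt$; see \cite[Section 2]{ABEM}.

Write $\partial_\theta$ for the derivative along rotations, and $\|f\|_*=\|f\|_2+\|\partial_\theta f\|_2$. The spectral gap for $\m$ \cite{AR,AG} and the decay of matrix coefficients \cite{Rat} give $\kappa\in(0,1)$ such that
\begin{equation}\label{e:mix}
\big|\operatorname{Cov}\big(f_1(q),f_2(q_t)\big)\big|\le Ce^{-\kappa|t|}\|f_1\|_*\|f_2\|_* .
\end{equation}
In particular $\int_0^Tf(q_t)\,dt$ has variance at most $CT\|f\|_*^2$. Finally, Dozier's theorem \cite[Theorem 1.1]{Do}, applied to orientation double covers, gives
\begin{equation}\label{e:doz}
\m\{q\text{ has two non-parallel cylinders of circumference at most }\e\}=O(\e^4).
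\end{equation}

\subsection{Cylinders and twisting}\label{s:cyl}

Suppose that $q$ has no horizontal or vertical cylinders. If $\alpha$ is the core of a maximal flat cylinder of $q$, with area $a_\alpha$ and holonomy $\pm(v_1,v_2)$, set
\[
t_\alpha:=\tfrac12\log|v_2/v_1|,\qquad n_\alpha:=\frac{a_\alpha}{|v_1v_2|},\qquad x_\alpha:=\tau(\alpha)\,n_\alpha .
\]
On $q_t$ the cylinder has modulus $n_\alpha/\big(2\cosh2(t-t_\alpha)\big)$. We call $x_\alpha$ the \emph{cost} of $\alpha$. For all other curves set $n_\alpha=x_\alpha=t_\alpha=0$.

\begin{lemma}\label{l:twist}
Let $s\le t$, and let $gX_0$ and $hX_0$ be within distance $D$ of $\gamma_s$ and $\gamma_t$. Then for every curve $\alpha$,
\[
\big|\tau(\alpha)d_\alpha(g,h)-x_\alpha 1_{[s,t]}(t_\alpha)\big|\le C(D).
\]
\end{lemma}

\begin{proof}
The surface $\gamma_t$ is thick and $hm_0$ has bounded length on it. By Rafi \cite[Section 4 and Theorem 4.3]{Ra}, the twisting of the horizontal foliation about $\alpha$ relative to $hm_0$ therefore agrees, up to an additive error $C(D)$, with its twisting across the maximal cylinder relative to the $q_t$-perpendicular. As in \cite[Section 2.5]{GMT}, the latter is the modulus times $e^{2(t-t_\alpha)}$, that is,
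\[
\tfrac12n_\alpha\big(1+\tanh2(t-t_\alpha)\big).
\]
Its sign does not depend on $t$. This number differs from $n_\alpha1_{t\ge t_\alpha}$ by at most the modulus, which is bounded because $\gamma_t$ is thick. Subtract the corresponding estimate at time $s$.
\end{proof}

The constants $c_{area}(\alpha_i)$ are defined as follows: the expected total area of the cylinders with core in $G\alpha_i$ and circumference at most $L$ is $c_{area}(\alpha_i)\,\pi L^2$.

\begin{lemma}\label{l:sv}
For $R>0$, the expected number of curves with $t_\alpha\in[0,T]$ and $x_\alpha>R$ is $cT/R$.
\end{lemma}

\begin{proof}
By the Siegel--Veech formula \cite{Ve,EM}, the expected counting measure of the pairs (area, holonomy) for cylinders of type $\alpha_i$ is a product $\sigma_i(da)\,dv$ on $(0,1]\times\mathbb R^2/\pm$. By definition $\int a\,d\sigma_i=2c_{area}(\alpha_i)$. In each of the two quadrants, the substitution $x=\tau(\alpha_i)a/|v_1v_2|$, $t=\frac12\log|v_2/v_1|$ gives $dv=\tau(\alpha_i)\,a\,x^{-2}dx\,dt$. Hence the pairs $(x_\alpha,t_\alpha)$ have intensity $c\,x^{-2}dx\,dt$.
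\end{proof}

Fix $R_0$ so that a cylinder with $|t_\alpha|\le1$ has modulus greater than $x_\alpha/R_0$ on $q$. Cores of cylinders of modulus greater than $1$ are pairwise disjoint, and are at bounded distance in $\C(S)$ from the systole. In particular, the number of curves with $|t_\alpha|\le1$ and $x_\alpha\ge R_0$ is uniformly bounded.

\section{An asymptotic distance formula}\label{s:dist}

This section is deterministic. In Section \ref{s:one} we compute the length of an element with one large twist. In Section \ref{s:many} we cut a word geodesic into pieces of that kind.

\subsection{One large twist}\label{s:one}

\begin{lemma}\label{l:one}
For $\e>0$ and $A\ge A_0$ there is $C$ such that for all $g$ and $\alpha$,
\[
\big||g|-\tau(\alpha)d_\alpha(1,g)\big|\le\e\,\tau(\alpha)d_\alpha(1,g)+CE,\qquad E:=1+\sum_{Y\ne\alpha}\cut{d_Y(1,g)}{A}.
\]
\end{lemma}

\begin{proof}
By (P2) we may assume $d_\alpha(1,g)>2B$. Then for every $Y$ cut by $\alpha$,
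\begin{equation}\label{e:between}
d_Y(1,\alpha),\ d_Y(\alpha,g)\le d_Y(1,g)+O(1).
\end{equation}
If $\alpha$ lies in $Y$, this is (P3). If $\alpha$ crosses $\partial Y$, then one of $d_\alpha(1,\partial Y)$ and $d_\alpha(g,\partial Y)$ exceeds $B$. By (P4), one of $d_Y(1,\alpha)$ and $d_Y(g,\alpha)$ is then at most $B$, and \eqref{e:between} follows.

Choose a marking with $\alpha$ as a base curve whose projections to $\alpha$, and to all subsurfaces disjoint from $\alpha$, are uniformly close to those of $m_0$ \cite[Section 2]{BM}. Write it as $am'$, with $m'$ in a fixed finite set of markings. Choose $k$ with $d_\alpha(\mathsf T_\alpha^ka,g)=O(1)$, so that $|k|=d_\alpha(1,g)+O(1)$.

Both $d_Y(1,a)$ and $d_Y(\mathsf T^k_\alpha a,g)$ are bounded for $Y=\alpha$. For any other $Y$ they are at most $d_Y(1,g)+O(1)$: this holds by construction if $Y$ is disjoint from $\alpha$, and by \eqref{e:between} otherwise. So (P2) and \eqref{e:thr} give $d_G(1,a)+d_G(\mathsf T_\alpha^ka,g)\le CE$. Finally,
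\[
d_G(a,\mathsf T^k_\alpha a)=|\mathsf T^k_{a^{-1}\alpha}|=(\tau(\alpha)+o(1))|k|,
\]
and the error is uniform because $a^{-1}\alpha$ lies in a fixed finite set.
\end{proof}

\subsection{Separated twists}\label{s:many}

\begin{proposition}\label{p:dist}
For $\e>0$ and $A\ge A_0$ there are $K$ and $C$ such that the following hold for every $g\in G$.
\begin{enumerate}
\item Let $\I$ be a set of curves with $d_\alpha(1,g)\ge A$, pairwise more than $K$ apart in $\C(S)$. Put
\[
W=\sum_{\alpha\in\I}\tau(\alpha)d_\alpha(1,g),\qquad E=1+\sum_{Y\notin\I}\cut{d_Y(1,g)}{A}.
\]
Then $\big||g|-W\big|\le\e W+CE$.
\item For every curve $\alpha$,
\[
|g|\ge(1-\e)\tau(\alpha)d_\alpha(1,g)-C-C\sum\cut{d_Y(1,g)}{A},
\]
where the sum is over proper subsurfaces $Y\ne\alpha$ with $d_S(\partial Y,\alpha)\le K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta$ be a base curve of $m_0$, and let $\Gamma$ be a geodesic of $\C(S)$ from $\beta$ to $g\beta$, identified with $[0,\Lambda]$. For $x\in G$ and proper $Y$, let $p(x)$ and $p(Y)$ be points of $\Gamma$ nearest to $x\beta$ and $\partial Y$. By hyperbolicity and (P3), there is a constant $b\ge B$ with these properties:
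\begin{itemize}
\item $p$ changes by at most $b$ along an edge of the Cayley graph;
\item if $p(x)$ and $p(y)$ are both at least $p(Y)+b$, or both at most $p(Y)-b$, then $d_Y(x,y)\le b$;
\item if $|p(x)-p(y)|\ge b$, then $d_S(x,\Gamma)\le d_S(x,y)+b$.
\end{itemize}

Fix a word geodesic from $1$ to $g$. For $u\in\mathbb R$, let $z(u)$ be its first vertex with $p\ge u$, or $g$ if there is none. Then $z$ moves monotonically along the geodesic, and $p(z(u))$ is within $b$ of the point of $[0,\Lambda]$ nearest to $u$. Consequently
\begin{equation}\label{e:side}
d_Y(1,z(u))\le b\ \text{ if }p(Y)\ge u+2b,\qquad d_Y(z(u),g)\le b\ \text{ if }p(Y)\le u-2b.
\end{equation}
Let $e(u)=d_G(z(u-2b),z(u+2b))$. Either $z(u-2b)=1$, or $z(u+2b)=g$, or the third property applies to these two points. In each case $d_S(z(u),\Gamma)\le C(e(u)+1)$. So for $u<v$,
\[
d_S(z(u),z(v))\le C\big(e(u)+e(v)+v-u+1\big).
\]
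For proper $Y$, apply \eqref{e:side} at $u\pm2b$ and $v\pm2b$ to obtain
\begin{multline*}
d_Y(z(u),z(v))\le 3b+1_{[u,v)}(p(Y))\,d_Y(1,g)\\
+\sum_\pm d_Y(z(u),z(u\pm2b))+\sum_\pm d_Y(z(v),z(v\pm2b)).
\end{multline*}
If the left side is at least $A'=6\max(A,3b)$, then one of the last five terms is at least a sixth of it, and so is at least $A$. Sum over $Y$, and apply (P2) to the last four terms. For any curve $\alpha$ this gives
\begin{equation}\label{e:piece}
\sum_{Y\ne\alpha}\cut{d_Y(z(u),z(v))}{A'}\le C\Big(\sum_{\substack{Y\ne\alpha,S\\ u\le p(Y)<v}}\cut{d_Y(1,g)}{A}+e(u)+e(v)+v-u+1\Big).
\end{equation}
The same inequality holds with no curve omitted on either side.

Let $J$ be a large integer, and let $K=8b(J+1)+10$. Every proper $Y$ with $d_Y(1,g)\ge A$ has boundary within distance $2$ of $\Gamma$. So the points $p(\alpha)$, $\alpha\in\I$, are more than $8b(J+1)$ apart. For $\alpha\in\I$, let $u_\alpha$ minimize $e$ among the points $p(\alpha)-4bj$, and let $v_\alpha$ minimize $e$ among the points $p(\alpha)+4bj$, where $1\le j\le J$. The values of $e$ at all these points are the lengths of non-overlapping parts of the word geodesic. Hence
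\[
\sum_{\alpha\in\I}\big(e(u_\alpha)+e(v_\alpha)\big)\le|g|/J .
\]
Cut the word geodesic at all the points $z(u_\alpha)$ and $z(v_\alpha)$. Its ends correspond to the parameters $-K$ and $\Lambda+K$, where $e=0$. By \eqref{e:side}, $d_\alpha(z(u_\alpha),z(v_\alpha))=d_\alpha(1,g)+O(1)$. Estimate the length of the piece containing $\alpha$ by Lemma \ref{l:one}, and the lengths of the remaining pieces by (P2). In both cases use the threshold $A'$ and \eqref{e:piece}. Adding up,
\[
\big||g|-W\big|\le\e W+C\big(E+|g|/J+\Lambda+K+\#\I\big),
\]
where $C$ does not depend on $J$. Take $J\ge C/\e$. Since $\#\I\le\Lambda+1=O(E)$, this proves (1) after renaming $\e$.

For (2) we may assume $d_\alpha(1,g)\ge A$. Take $\I=\{\alpha\}$, and bound $|g|$ below by the length of the single piece from $z(u_\alpha)$ to $z(v_\alpha)$. For this piece, every $Y$ contributing to the right side of \eqref{e:piece} has $d_S(\partial Y,\alpha)\le K$.
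\end{proof}

\section{Lebesgue measure sampling}\label{s:leb}

In Sections \ref{s:rec} and \ref{s:sep} we show that the large twists along a typical geodesic are usually far apart in the curve complex. In Section \ref{s:trim} we add up their costs, and in Section \ref{s:word} we deduce Theorem \ref{t:leb}.

\subsection{Recurrence and progress in the curve complex}\label{s:rec}

\begin{lemma}\label{l:rec}
Let $O\subset\MQ$ be open and nonempty, and let $k\ge1$. The set of $q$ which spend time at most $\sqrt T$ in $O$ during $[0,T]$ has measure $O(T^{-k})$.
\end{lemma}

\begin{proof}
Choose $0\le\phi\le1_O$ with mean $\bar\phi>0$ and with bounded first derivatives along $SL(2,\mathbb R)$. Let
\[
\psi(q)=\Big(\frac1L\int_0^L\phi(q_t)\,dt-\bar\phi\Big)^2,\qquad \Psi_j(q)=\prod_{i=1}^j\psi(q_{b_iL}),
\]
where $b_1=0$ and $b_{j+1}=(2b_j+5)/\kappa$. By \eqref{e:mix}, $\int\psi=O(1/L)$. The rotation derivative of $\phi(q_t)$ is $O(e^{2|t|})$, so $\|\Psi_j\|_*=O(e^{2(b_j+1)L})$. A second application of \eqref{e:mix} gives
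\[
\int\Psi_{j+1}\le\int\Psi_j\int\psi+O(e^{-L}).
\]
Thus $\int\Psi_k=O(L^{-k})$. If $T=(b_k+1)L$ is large, then $\Psi_k\ge(\bar\phi/2)^{2k}$ on the set in question.
\end{proof}

\begin{corollary}\label{c:prog}
There is $D_0$ such that for all $K$ and $k$, the following holds outside a set of measure $O(T^{-k})$. There are times $-T\le t_-<0$ and $1<t_+\le T$ such that $\gamma_{t_\pm}$ are within $D_0$ of $GX_0$, and $d_S(\gamma_0,\gamma_t)\ge K$ for all $t\notin(t_-,t_+)$.
\end{corollary}

\begin{proof}
Fix a pseudo-Anosov axis; its image in $\C(S)$ is unbounded. Given $K'$, we can therefore find $L>1$ and a nonempty open set $O$ such that, for $q\in O$, the segment $\gamma[0,L]$ stays within distance $1$ of a translate of the axis and satisfies $d_S(\gamma_0,\gamma_L)\ge K'$. Outside a set of measure $O(T^{-k})$, the orbit of $q$ visits $O$ at some time $t_-\in[-T,-L]$ and at some time $t_+-L\in[0,T-L]$. For $K'$ large the conclusion follows from (P1).
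\end{proof}

\subsection{Separation of large twists}\label{s:sep}

Set $\kappa_1=\kappa/8$.

\begin{lemma}\label{l:pair}
Let $L\ge1$ and $R\ge R_0$. The expected number of pairs $\alpha\ne\beta$ with $t_\alpha\in[0,1]$, $|t_\beta-t_\alpha|\le L$ and $x_\alpha,x_\beta\ge R$ is $O(LR^{-2}+R^{-1-\kappa_1})$.
\end{lemma}

\begin{proof}
First, almost no $q=(\xi,\eta)$ has two parallel maximal cylinders. Their cores would be disjoint and would satisfy $i(\alpha,\xi)i(\beta,\eta)=i(\beta,\xi)i(\alpha,\eta)$. For fixed minimal $\eta$, this is a nontrivial linear condition on the Dehn--Thurston coordinates of $\xi$.

Let $P_j$ be the expected number of pairs as in the statement with $t_\beta\in[j,j+1]$. The number of such pairs is bounded, and both cylinders have circumference $O(e^{|j|}R^{-1/2})$ on $q$. So \eqref{e:doz} gives $P_j=O(e^{4|j|}R^{-2})$.

Now let $N(q)$ be the number of cylinders of modulus greater than $R/R_0$. This function is bounded and rotation invariant, and it has mean $O(1/R)$ by Lemma \ref{l:sv}. By \eqref{e:mix},
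\[
P_j\le\int N(q)N(q_j)\,d\m=O(R^{-2}+e^{-\kappa|j|}R^{-1}).
\]
Use the first bound for $|j|\le\frac18\log R$, and the second for the other $j$.
\end{proof}

Call $\alpha$ \emph{$K$-crowded} if $x_\alpha\ge R_0$ and some $\beta\ne\alpha$ has $x_\beta\ge x_\alpha$ and $d_S(\alpha,\beta)\le K$.

\begin{lemma}\label{l:crowd}
For almost every $q$ and every $K$, the $K$-crowded curves with $t_\alpha\in[0,T]$ have total cost $O(T)$.
\end{lemma}

\begin{proof}
Consider a crowded curve with $t_\alpha\in[0,1]$ and $x_\alpha\in[R,2R)$, and let $\beta$ be as in the definition. Then $d_S(\gamma_0,\gamma_{t_\beta})\le K+O(1)$. By Corollary \ref{c:prog}, this forces $|t_\beta-t_\alpha|\le\sqrt R$ outside a set of measure $O(R^{-2})$. By Lemma \ref{l:pair}, the expected total cost of such curves is $O(R^{-\kappa_1})$. This is summable over $R=2^jR_0$, so the ergodic theorem applies.
\end{proof}

\subsection{Sums of costs}\label{s:trim}

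Let $\Sigma_T$ and $M_T$ be the sum and the maximum of the costs of the curves with $t_\alpha\in[0,T]$ and $x_\alpha\ge R_0$. There are $O(T)$ such curves. Part (1) below is a weighted form of Gadre's strong law \cite{Ga2,Ga3}, and its proof is the truncation argument of \cite{DV}.

\begin{proposition}\label{p:sum}
\begin{enumerate}
\item Almost surely $\Sigma_T=M_T+(c+o(1))\,T\log T$.
\item Almost surely $M_T\ge T^{0.995}$ for all large $T$, and $\limsup M_T/(T\log T)=\infty$. However, $M_T/(T\log T)\to0$ in measure.
\item There is $C$ such that for every probability measure $\m'\ll\m$ and every $\lambda>0$,
\[
\limsup_{R\to\infty}\m'\{M_{\lambda R}\le R\}\le1-c\lambda+C\lambda^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth $\chi\ge0$ with support in $[-1,1]$ and integral $1$. For a Lipschitz function $F\ge0$ which vanishes on $[0,R_0]$ and is eventually constant, put $f_F(q)=\sum_\alpha\chi(t_\alpha)F(x_\alpha)$. The sum has boundedly many nonzero terms, and the rotation derivatives of $t_\alpha$ and $\log x_\alpha$ are bounded where $|t_\alpha|\le1$. So Lemma \ref{l:sv} gives
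\begin{equation}\label{e:fF}
\int f_F\,d\m=c\int\frac{F(x)}{x^2}\,dx,\qquad \|f_F\|_*^2\le C\int\Big(\frac{F(x)^2}{x^2}+F'(x)^2\Big)dx .
\end{equation}

(1) Let $T_j=(1+\e)^j$ and $b_j=T_j(\log T_j)^{3/4}$. By Lemma \ref{l:pair}, the probability that two curves with $t_\alpha\in[0,T_j]$ have cost above $b_j$ is $O(j^{-3/2})$. Hence almost surely, for large $j$ and $T\in[T_{j-1},T_j]$,
\[
\Sigma_T-M_T=\sum_{t_\alpha\in[0,T]}F_j(x_\alpha)+O(b_j),\qquad F_j(x):=(\min(x,b_j)-R_0)_+ .
\]
The sum on the right lies between the integrals of $f_{F_j}(q_t)$ over $[1,T_{j-1}-1]$ and over $[-1,T_j+1]$. By \eqref{e:fF}, $f_{F_j}$ has mean $c\log(b_j/R_0)\sim c\log T_j$, and both integrals have variance $O(T_jb_j)$. So they deviate from their means by more than $\e T_j\log T_j$ with probability $O(j^{-5/4})$. Apply the Borel--Cantelli lemma and let $\e\to0$.

(2) Let $f_R$ be $f_F$ for $F(x)=\min(1,(x/R-1)_+)$. Its mean is a constant multiple of $1/R$, and $\|f_R\|_*^2=O(1/R)$. Chebyshev's inequality for $\int_1^{T-1}f_R(q_t)\,dt$ gives $\m\{M_T\le R\}=O(R/T)$. The first claim follows by Borel--Cantelli along $T=2^j$.

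Next let $R_j=j\log j\log\log j$. The means of the partial sums of $\sum_jf_{R_j}(q_j)$ tend to infinity, and by \eqref{e:mix} the variances are bounded by a multiple of the means. So the series diverges almost surely, and $M_{j+1}\ge R_j$ infinitely often. The last claim follows from $\m\{M_T>R\}\le cT/R$.

(3) Let $Z$ count the curves with $t_\alpha\in[0,\lambda R]$ and $x_\alpha>R$, and let $\Omega_R=\{Z\ge1\}$. Lemmas \ref{l:sv} and \ref{l:pair} give
\[
\m(\Omega_R)\ge\mathbb EZ-\mathbb E\,Z(Z-1)\ge c\lambda-C\lambda^2-o(1).
\]
We pass to $\m'$ by Eagleson's argument \cite{Ea}. Flowing for a fixed time changes $\Omega_R$ by a set of measure $O(1/R)$. So every weak-$*$ limit of the functions $1_{\Omega_R}$ is flow invariant, hence constant. Therefore $\m'(\Omega_R)-\m(\Omega_R)\to0$.
\end{proof}

\subsection{The word metric}\label{s:word}

\begin{proposition}\label{p:word}
For almost every $q$ and every $D$, if $hX_0$ is within $D$ of $\gamma_T$, then as $T\to\infty$,
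\[
\tw(h)=M_T+O(1),\qquad |h|=(1+o(1))\,(cT\log T+M_T).
\]
\end{proposition}

\begin{proof}
We may assume $D\ge d_\T(X_0,\gamma_0)$. The first claim follows from Lemma \ref{l:twist}. By the same lemma, there is $A\ge A_0$ such that $d_\alpha(1,h)\ge A$ implies $t_\alpha\in[0,T]$ and $x_\alpha\ge R_0$. Given $\e$, take $K$ from Proposition \ref{p:dist}. Let $\I$ consist of the curves with $d_\alpha(1,h)\ge A$ which are not $K$-crowded. These are pairwise more than $K$ apart. Lemmas \ref{l:twist} and \ref{l:crowd} give $W=\Sigma_T+O(T)$, and together with (P5) they give $E=O(T)$. Hence $\big||h|-\Sigma_T\big|\le\e\Sigma_T+O(T)$, and Proposition \ref{p:sum}(1) finishes the proof.
\end{proof}

Suppose that $\xi\in\PMF$ is a random point with absolutely continuous law. Choose an independent backward endpoint $\eta$ with law $\leb$, and shift a measurably chosen time origin by an independent uniform amount in $[0,1]$. The result is a random differential $q$ whose law is absolutely continuous. We call its geodesic the \emph{reference geodesic} of $\xi$.

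\begin{proof}[Proof of Theorem \ref{t:leb}]
The ray from $X_0$ to $\xi$ is almost surely asymptotic to the reference geodesic. So the first limit follows from Proposition \ref{p:word}. By the ergodic theorem, every $t$ is within $o(t)$ of a thick time on either side.

Kingman's theorem, applied to the returns of the time-one map to the thick part, shows that $d_{rel}(1,h_t)/t$ converges to a constant $\ell_{rel}$, which is finite by (P1). It is positive by (P1) as well, since the set $O$ in the proof of Corollary \ref{c:prog} is visited with positive frequency. Thus at thick times
\[
\frac{\rho_t}{\log t}=\frac{1+o(1)}{\ell_{rel}}\Big(c+\frac{M_t}{t\log t}\Big).
\]
The remaining claims follow from Proposition \ref{p:sum}(2). For the lower limit, use a sequence of times along which $M_t/(t\log t)\to0$ almost surely.
\end{proof}

\section{Hitting measure sampling}\label{s:hit}

Section \ref{s:rw} contains two estimates valid for every non-elementary walk. We then assume that $\nu$ is not singular. In Section \ref{s:lower} we show that large twists of the limit geodesic must come from single steps of the walk. In Section \ref{s:upper} we show conversely that large twists of single steps survive in the limit. Section \ref{s:wtail} passes from twists to word length.

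\subsection{Random walks}\label{s:rw}

Let $\mu$ be non-elementary. By Kaimanovich and Masur \cite{KM}, $w_nX_0$ converges almost surely to a uniquely ergodic point $\xi^+\in\PMF$. Its law $\nu$ is non-atomic, and is the unique $\mu$-stationary probability measure. The drift $\ell=\ell(\mu)$ is positive by \cite{MT} and (P1). If it is finite, then $d_\T(X_0,w_nX_0)/n\to\ell$ almost surely, by Kingman's theorem. Whether or not it is finite, Choi's large deviation bound \cite{Ch} gives
\begin{equation}\label{e:drift}
\PP\{d_\T(X_0,w_nX_0)\le\ell'n\}\to0\qquad\text{for all }\ell'<\ell.
\end{equation}

\begin{lemma}\label{l:track}
For every $\e>0$ there is $D$ such that, for every $\eta\in\PMF$, the geodesic from $\eta$ to $\xi^+$ passes within $D$ of $X_0$ with probability at least $1-\e$.
\end{lemma}

\begin{proof}
Otherwise there are points $\eta_n\to\eta$ such that the geodesic from $\eta_n$ to $\xi^+$ misses the ball of radius $n$ about $X_0$ with probability greater than $\e$. Almost surely $\xi^+$ is uniquely ergodic and different from $\eta$, so the two fill. The geodesics from $\eta_n$ to $\xi^+$ then converge to the geodesic from $\eta$ to $\xi^+$, and their distances to $X_0$ are bounded. This is a contradiction.
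\end{proof}

\begin{lemma}\label{l:gap}
There are $C$ and $\delta_0>0$ with $\PP\{w_k\beta=\alpha\}\le Ce^{-\delta_0k}$ for all curves $\alpha,\beta$ and all $k\ge0$.
\end{lemma}

\begin{proof}
For some $n$, the support of $\mu^{*n}$ contains free generators $a,b$ of a purely pseudo-Anosov group \cite{FM}. This group acts freely on curves. Let $\pi$ be the permutation representation of $G$ on square-summable functions on the set of curves, and let $Q=\frac14(\pi(a)+\pi(b))^2$. The operator $Q^*Q$ comes from a symmetric measure whose support contains the non-commuting elements $a^{-1}b$ and $a^{-2}ba$. So $\|Q\|<1$ by Kesten's theorem \cite{Ke}. Hence $\|\pi(\mu)^{2n}\|<1$, and the probability in question is a matrix coefficient of $\pi(\mu)^k$.
\end{proof}

For the rest of Section \ref{s:hit}, assume that $\nu$ is not singular. Its absolutely continuous part is stationary, so $\nu\ll\leb$ by uniqueness. Let $\gamma$ be the reference geodesic of $\xi^+$, with auxiliary choices independent of the walk. Put
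\[
\bar\mu(R):=\mu\{\tw(g)>R\}.
\]

Given $\e$, take $D$ from Lemma \ref{l:track}. Call $n$ \emph{close} if $w_nX_0$ is within $D$ of some point $\gamma_{s_n}$. If $\sigma$ is a finite stopping time, then $w_\sigma^{-1}\xi^+$ has law $\nu$ and is independent of $w_\sigma^{-1}\eta$. Therefore
\begin{equation}\label{e:close}
\PP\{\sigma\text{ is close}\}\ge1-\e .
\end{equation}
Along close indices $s_n\to+\infty$, since $w_nX_0$ converges to $\xi^+$ and not to the uniquely ergodic point $\eta$. Thus $s_n=d_\T(X_0,w_nX_0)+O(1)$. By Propositions \ref{p:word} and \ref{p:sum}(2), there is an almost surely finite random variable $H$ such that for all close $n$,
\begin{equation}\label{e:H}
|w_n|\le H\,(1+\tw(w_n))^{1.01}.
\end{equation}

\subsection{The lower bound}\label{s:lower}

\begin{proposition}\label{p:lower}
We have $\liminf_{R\to\infty}R\,\bar\mu(R)\ge c\,\ell$.
\end{proposition}

\begin{proof}
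Suppose that $R\bar\mu(R)\to\theta<\infty$ along a sequence $R\to\infty$. All limits below are along this sequence. Fix $\lambda\in(0,1)$, and set
\[
N=\lfloor\lambda R\rfloor,\qquad k=\lceil(\log R)^2\rceil,\qquad r=R^{0.9}.
\]
Say that $\alpha$ is \emph{active} on an integer interval $[a,b]\subset[0,N]$ if $d_G(w_a,w_b)\le R^2$ and $d_\alpha(w_a,w_b)\ge A_0$. Let $\mathcal E$ be the event that
\begin{itemize}
\item[(i)] $\tw(g_n)\le R$ for all $n\le N$, and
\item[(ii)] no curve is active on two intervals $[a,b]$ and $[a',b']$ with $a'\ge b+k$.
\end{itemize}
Consider two such intervals, and condition on the steps inside them. If $\alpha$ is active on both, then by (P2) each of $w_b^{-1}\alpha$ and $w_{a'}^{-1}\alpha$ lies in a known set of size $O(R^2)$. The independent element $w_b^{-1}w_{a'}$ maps the second curve to the first. By Lemma \ref{l:gap} and a union bound, (ii) fails with probability $O(R^8e^{-\delta_0k})$. Hence
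\[
\PP(\mathcal E)\to e^{-\lambda\theta}>0 .
\]

Suppose that $\mathcal E$ holds, that $n\le N$, and that $|w_i|\le R^{1.1}$ for all $i\le n$. We claim that
\begin{equation}\label{e:window}
\tw(w_n)\le C+\max_i\sum_{i\le j\le\min(i+k,n)}\tw(g_j).
\end{equation}
Indeed, given $\alpha$ with $d_\alpha(1,w_n)\ge A_0$, let $i$ be the first index with $d_\alpha(1,w_i)\ge A_0$. Then $d_\alpha(1,w_{i-1})<A_0$. If $i+k\le n$, then also $d_\alpha(w_{i+k},w_n)<A_0$ by (ii). The triangle inequality gives \eqref{e:window}.

\medskip\noindent\emph{Step 1: on $\mathcal E$, outside probability $o(1)$, we have $|w_n|\le R^{1.1}$ for all $n\le N$.}
Let $\sigma$ be the first $n$ with $|w_n|>R^{1.1}$. On $\mathcal E\cap\{\sigma\le N\}$, apply \eqref{e:window} with $n=\sigma-1$ to get $\tw(w_\sigma)\le C+(k+2)R$. If $\sigma$ is also close, then \eqref{e:H} gives $R^{1.1}\le CH(kR)^{1.01}$, which has probability $o(1)$. So $\PP(\mathcal E\cap\{\sigma\le N\})\le\e+o(1)$ by \eqref{e:close}, and $\e$ is arbitrary. We now remove this event from $\mathcal E$.

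\medskip\noindent\emph{Step 2: eventually $\bar\mu(2r)\le R^{-0.6}$.}
Suppose this fails along a subsequence. Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first $n>\sigma_j$ with $\tw(w_{\sigma_j}^{-1}w_n)>r$. By subadditivity, every $n$ with $\tw(g_n)>2r$ is one of the $\sigma_j$. So these stopping times are finite, and for $J=\lceil R^{1/3}\rceil$ we have $\PP\{\sigma_J\le N\}\to1$.

By \eqref{e:close} and Markov's inequality, with probability at least $1-4\e$ there are at least $J/2$ indices $j<J$ for which $\sigma_j$ and $\sigma_{j+1}$ are both close. Assume this, together with $\mathcal E$, $\sigma_J\le N$ and $d_\T(X_0,\gamma_0)\le R$. For each such $j$, choose $\alpha$ with $\tau(\alpha)d_\alpha(w_{\sigma_j},w_{\sigma_{j+1}})>r$. By Lemma \ref{l:twist} and Step 1,
\[
x_\alpha\ge r/2,\qquad |t_\alpha|\le CR^{1.1}.
\]
By (ii), a curve is chosen at most $k+1$ times. So at least $J/(2k+2)\ge R^{0.3}$ curves satisfy these two inequalities. Under $\m$, the expected number of such curves is $O(R^{0.2})$, by Lemma \ref{l:sv}. By absolute continuity, the probability of finding $R^{0.3}$ of them tends to zero. We conclude that $e^{-\lambda\theta}\le4\e$, which is false for small $\e$.

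\medskip\noindent\emph{Step 3: the largest twist.}
By Step 2, the probability that two steps with $\tw>2r$ occur at indices in $[1,N]$ at most $k$ apart is at most $NkR^{-1.2}=o(1)$. So on $\mathcal E$, outside probability $o(1)$, \eqref{e:window} gives
\[
\tw(w_N)\le C+R+2kr=(1+o(1))R .
\]
Fix $0<\ell'<\ell$. By \eqref{e:drift} and \eqref{e:close}, with probability at least $1-\e-o(1)$ the index $N$ is close and $s_N\ge\ell'\lambda R$. In that case $M_{\ell'\lambda R}\le\tw(w_N)+O(1)$ by Proposition \ref{p:word}. Hence
\[
\PP\{M_{\ell'\lambda R}\le(1+\e)R\}\ge e^{-\lambda\theta}-\e-o(1).
\]
Compare this with Proposition \ref{p:sum}(3), and let $\e\to0$. We find
\[
e^{-\lambda\theta}\le1-c\,\ell'\lambda+C(\ell'\lambda)^2 .
\]
Letting $\lambda\to0$ gives $\theta\ge c\,\ell'$.
\end{proof}

If $\ell=\infty$, this proves Theorem \ref{t:tail}, because $\tw(g)\le C(|g|+1)$. From now on, assume $\ell<\infty$.

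\subsection{The upper bound}\label{s:upper}

Let $\B\subset G$. We say that a curve $\alpha$ is \emph{$(\B,D)$-marked} if there are $u,v\in G$, with $uX_0$ and $vX_0$ within $D$ of $\gamma$, such that $u^{-1}v\in\B$ and $\tau(\alpha)d_\alpha(u,v)=\tw(u^{-1}v)$. The \emph{rate} of a family of curves is the lower limit, as $T\to\infty$, of $1/T$ times the number of its members with $t_\alpha\in[0,T]$.

\begin{lemma}\label{l:transfer}
For every $\e>0$ there is $D$ such that, for all large $R$ and all $\B\subset\{\tw>R\}$, the $(\B,D)$-marked curves almost surely have rate at least $(1-3\e)\mu(\B)/\ell$.
\end{lemma}

\begin{proof}
As in \cite{KM}, extend the walk to negative times. Let $\xi^-=\lim w_{-n}X_0$, and let $\gamma^*$ be the geodesic from $\xi^-$ to $\xi^+$. For each $g$, choose a curve $\beta(g)$ realizing $\tw(g)$, and put $\alpha^{(n)}=w_{n-1}\beta(g_n)$. Call $n$ \emph{good} if $w_{n-1}X_0$ and $w_nX_0$ are within $D-1$ of $\gamma^*$, and there is no $n'>n$ with $\tw(g_{n'})>R$ and $\alpha^{(n')}=\alpha^{(n)}$.

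Condition on $g_1$. The points $\xi^-$ and $g_1^{-1}\xi^+$ are independent, and their laws are the harmonic measures of the reflected walk and of the original walk. Apply Lemma \ref{l:track} to both walks. For $D$ large, $X_0$ and $g_1X_0$ are then both within $D-1$ of $\gamma^*$ with conditional probability at least $1-2\e$.

The equation $\alpha^{(n')}=\alpha^{(1)}$ says that $g_2\cdots g_{n'-1}$ maps $\beta(g_{n'})$ to $g_1^{-1}\beta(g_1)$. By Lemma \ref{l:gap}, the conditional probability that this happens for some $n'>1$ with $\tw(g_{n'})>R$ is $O(\bar\mu(R))$. This is less than $\e$ for $R$ large.

By the ergodic theorem, the good indices with $g_n\in\B$ have density at least $(1-3\e)\mu(\B)$. Their curves $\alpha^{(n)}$ are distinct. Since $\gamma^*$ is asymptotic to $\gamma$, all but finitely many of these curves are marked. By Lemma \ref{l:twist}, they satisfy $t_{\alpha^{(n)}}=\ell n+o(n)$.
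\end{proof}

Take $\B=\{\tw>R\}$. Marked curves then have cost greater than $R-C(D)$. By Lemma \ref{l:sv} and the ergodic theorem, their rate is at most $c/(R-C(D))$. Hence $\limsup R\bar\mu(R)\le c\,\ell$. With Proposition \ref{p:lower}, this gives
\begin{equation}\label{e:twtail}
R\,\bar\mu(R)\to c\,\ell .
\end{equation}

\subsection{Tails in the word metric}\label{s:wtail}

\begin{proof}[Proof of Theorem \ref{t:tail}]
It remains to prove the two claims about $|g|$. Fix $\e>0$, and put $L=R^{\kappa_1/8}$ and $R'=R^{1-\kappa_1/4}$, so that $LR'=o(R)$. Let $\B$ be the set of $g$ with $\tw(g)>R'$ for which one of the following holds:
\begin{itemize}
\item[(a)] $|g|<(1-\e)\tw(g)-\e R$;
\item[(b)] $d_\T(X_0,gX_0)\le L$ and $|g|>(1+\e)\tw(g)+\e R$.
\end{itemize}
We show that $\mu(\B)=o(1/R)$.

Let $D$ be given by Lemma \ref{l:transfer} with $1/6$ in place of $\e$. Let $K$ be given by Proposition \ref{p:dist} for $\e$ and $A=A_0+4B$. Let $K'$ be large in terms of $K$, $D$ and $D_0$. Call a curve $\alpha$ of cost at least $R'/2$ \emph{exceptional} if either
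\begin{itemize}
\item another curve $\beta$ of cost at least $R'/2$ has $|t_\beta-t_\alpha|\le3L$, or
\item the conclusion of Corollary \ref{c:prog}, with constant $K'$ and $T=L$, fails for $q_{\lfloor t_\alpha\rfloor}$.
\end{itemize}
By Lemma \ref{l:pair}, Corollary \ref{c:prog} and the ergodic theorem, the exceptional curves have rate $o(1/R)$. By Lemma \ref{l:transfer}, it suffices to show that for large $R$ every $(\B,D)$-marked curve is exceptional.

Suppose that $\alpha$ is marked by $u$ and $v$ and is not exceptional. By Lemma \ref{l:twist} its cost is at least $R'/2$. After possibly exchanging $u$ and $v$, the points $uX_0$ and $vX_0$ are within $D$ of $\gamma_s$ and $\gamma_t$, where $s\le t_\alpha\le t$. By Lemma \ref{l:twist} and (P5), whenever $u'X_0$ and $v'X_0$ are within $\max(D,D_0)$ of $\gamma[t_\alpha-3L,t_\alpha+3L]$,
\begin{equation}\label{e:rest}
\sum_{Y\ne\alpha}\cut{d_Y(u',v')}{A_0}=O(LR')=o(R).
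\end{equation}
If $d_\T(uX_0,vX_0)\le L$, this applies to $u$ and $v$ themselves, and Lemma \ref{l:one} rules out (b).

To rule out (a), let $t_-<t_\alpha<t_+$ be the times on $\gamma$ provided by Corollary \ref{c:prog}. If $t\le t_+$, put $v'=v$. Otherwise choose $v'X_0$ within $D_0$ of $\gamma_{t_+}$. In the second case, (P1) and the choice of $K'$ show that geodesics of $\C(S)$ from $v'm_0$ to $vm_0$ stay more than $K+2$ from $\alpha$. Define $u'$ in the same way. By (P3),
\[
d_Y(u,v)\le d_Y(u',v')+2B
\]
for all proper $Y$ with $d_S(\partial Y,\alpha)\le K$. By \eqref{e:thr} and \eqref{e:rest}, the sum in Proposition \ref{p:dist}(2) is $o(R)$, which rules out (a). This contradicts $u^{-1}v\in\B$. So $\mu(\B)=o(1/R)$.

Since $\e$ is arbitrary, (a) and \eqref{e:twtail} now give $\liminf R\,\mu\{|g|>R\}\ge c\,\ell$.

Suppose finally that all Teichm\"uller moments are finite. Then $\mu\{d_\T(X_0,gX_0)>L\}=o(1/R)$. An element with $d_\T(X_0,gX_0)\le L$ and $\tw(g)\le R'$ has length $o(R)$, by (P2) and (P5). So outside a set of measure $o(1/R)$, the inequality $|g|>R$ implies $(1+\e)\tw(g)>(1-\e)R$. Then \eqref{e:twtail} gives $\limsup R\,\mu\{|g|>R\}\le c\,\ell$.
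\end{proof}

\section{An absolutely continuous harmonic measure}\label{s:exist}

We prove Theorem \ref{t:exist} by writing a bump function on $\PMF$ as a convex combination of its own translates. The idea of repeatedly subtracting translates is due to Connell and Muchnik \cite{CM}, and it also underlies \cite{ER}. We control the remainder as in Young's coupling argument \cite{Yo}. We work modulo the finite kernel of the action of $G$ on $\T$; any lift of the resulting measure to $G$ will do.

\subsection{A cross-section with contracting returns}

Choose a unit area differential $q^0=(\xi_0,\eta_0)$ in the principal stratum, with both foliations uniquely ergodic, with trivial stabilizer, and with non-periodic orbit in $\MQ$. Near $q^0$, the real and imaginary parts of period coordinates are linear coordinates for the two foliations. In these coordinates Thurston measure is Lebesgue measure, and the area $i(\xi,\eta)$ is a nondegenerate bilinear form.

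Let $\Delta$ be a small Euclidean ball about $\xi_0$ in the slice $i(\cdot,\eta_0)=1$, and let $\Delta^*$ be a small ball about $\eta_0$ in the slice $i(\xi_0,\cdot)=1$. We regard both also as subsets of $\PMF$. Every pair in $\Delta\times\Delta^*$ fills. Give $\Delta$ and $\Delta^*$ their Hilbert metrics, in which the logarithm of any positive linear form is $1$-Lipschitz.

Call $g$ a \emph{contraction} if $g\Delta\subset\Delta$ and $g^{-1}\Delta^*\subset\Delta^*$, and both maps are $\frac1{10}$-Lipschitz. Let $\Delta_1$ and $\Delta_2$ be the open Hilbert balls about $\xi_0$ of radii $r<1$ and $r/2$. Define $\Delta_1^*$ and $\Delta_2^*$ similarly, and set
\[
\mathcal S_j=\{(\xi,\eta):[\xi]\in\Delta_j,\ \eta\in\Delta_j^*,\ i(\xi,\eta)=1\},\qquad j=1,2,
\]
where $\eta$ is normalized by $i(\xi_0,\eta)=1$.

\begin{lemma}\label{l:contr}
If $r$ is small enough, the following holds. Whenever $q\in\mathcal S_1$ and $q_t\in g\mathcal S_1$, with $t\ge0$ and $g\ne1$, we have $t\ge1$ and $g$ is a contraction.
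\end{lemma}

\begin{proof}
Consider a sequence of such returns with $r\to0$. By proper discontinuity and the choice of $q^0$, we have $t\to\infty$. Write $q=(\xi,\eta)$ and $q_t=g(\xi',\eta')$. Uniformly for $\zeta\in\Delta$,
\[
\frac{i(g\zeta,\xi)}{i(g\zeta,\eta)}=e^{-2t}\,\frac{i(\zeta,\xi')}{i(\zeta,\eta')}\to0 .
\]
So every projective limit of points $g\zeta$ has zero intersection with $\xi_0$, and therefore equals $[\xi_0]$. Thus $g\Delta$ shrinks to $[\xi_0]$. Symmetrically, $g^{-1}\Delta^*$ shrinks to $[\eta_0]$.

Once $g\Delta\subset\Delta$ and $g^{-1}\Delta^*\subset\Delta^*$, the identity $i(g\zeta,\zeta')=i(\zeta,g^{-1}\zeta')$ and nondegeneracy show that $g$ and $g^{-1}$ are linear on the cones over $\Delta$ and $\Delta^*$ respectively. By Birkhoff's contraction theorem \cite{Bi}, a linear self-map of a cone whose image has Hilbert diameter $\delta$ is $\tanh(\delta/4)$-Lipschitz. So $g$ is eventually a contraction.
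\end{proof}

Fix such an $r$. For $\xi\in\Delta_1$, the orbit of $(\xi,\eta_0)$ meets translates $g_1\mathcal S_1,g_2\mathcal S_1,\dots$ at successive positive times. We call $g_1,g_2,\dots$ the \emph{visits} of $\xi$. By Lemma \ref{l:contr}, $g_1$ and all $g_j^{-1}g_{j+1}$ are contractions. A visit $g$ occurs at time
\[
t(g)=\log i(\xi_0,g^{-1}\eta_0)=d_\T(X_0,gX_0)+O(1),
\]
which does not depend on $\xi$. Let $\mathcal G$ be the set of all visits of points of $\Delta_1$. An element $g\in\mathcal G$ is a visit of $\xi\in\Delta_1$ exactly when $\xi\in g\Delta_1$. We call the visit \emph{central} if $\xi\in g\Delta_2$. Let $N_T(\xi)$ be the number of central visits up to time $T$.

\begin{lemma}\label{l:visits}
For every $k$, the set $\{\xi\in\Delta_1:N_{T+2}(\xi)\le\sqrt T\}$ has Euclidean measure $O(T^{-k})$.
\end{lemma}

\begin{proof}
Suppose that the orbit of a point $(\xi,\eta)\in\mathcal S_1$ meets $g\mathcal S_2$ at time $t>0$. Since $g$ is a contraction, $[g^{-1}\eta_0]$ is within $r/10$ of $[g^{-1}\eta]\in\Delta^*_2$, so it lies in $\Delta_1^*$. Moreover,
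\[
|t(g)-t|=\Big|\log\frac{i(g\xi_0,\eta_0)}{i(g\xi_0,\eta)}\Big|\le r .
\]
Hence $g$ is a central visit of $[\xi]$.

Let $O_j=\{q_s:q\in\mathcal S_j,\ 0<s<1/2\}$. These open sets embed in $\MQ$, and on them $\m$ is comparable to $d\xi\,d\eta\,ds$. If $N_{T+2}(\xi)\le\sqrt T$ and $T\ge1$, then every point of $O_1$ with forward endpoint $\xi$ spends time at most $\sqrt T$ in the image of $O_2$ during $[0,T]$. Apply Lemma \ref{l:rec}.
\end{proof}

\subsection{Construction of the measure}

Let $\mathfrak d=\dim\MF$. Multiplying Thurston measure by a nonnegative function homogeneous of degree $-\mathfrak d$ gives a scale invariant measure, and hence a measure on $\PMF$. This correspondence is $G$-equivariant. Let $\phi=(1-d_\Delta(\xi_0,\cdot)/r)_+$, extended by zero to $\PMF$, and put
\[
\omega=i(\cdot,\eta_0)^{-\mathfrak d},\qquad \Phi=\phi\,\omega .
\]
Then $\Phi$ corresponds to a multiple of $\phi\,d\xi$ on $\Delta$. We define weights $\mu(g)$, $g\in\mathcal G$, in order of increasing $t(g)$, by
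\[
\Phi_{<g}=\Phi-\sum_{t(g')<t(g)}\mu(g')\,\Phi\circ g'^{-1},\qquad u_g=\frac{\Phi_{<g}\circ g}{\omega},\qquad \mu(g)=\tfrac12\inf_{\Delta_1}u_g .
\]
Each sum is finite, and $u_g$ is a locally Lipschitz function on $\Delta$. Subtracting the term for $g$ replaces $u_g$ by $u_g-\mu(g)\phi\ge u_g/2$. Also, no point has two visits at the same time. By induction, the remainders
\[
\Phi_T=\Phi-\sum_{t(g)\le T}\mu(g)\,\Phi\circ g^{-1}
\]
are positive over $\Delta_1$ and vanish elsewhere.

\begin{lemma}\label{l:decay}
There is $\delta>0$ such that $\Phi_T(\xi)\le Ce^{-\delta N_T(\xi)}$ for all $\xi\in\Delta_1$.
\end{lemma}

\begin{proof}
First let $\xi\in\Delta_1$ lie outside the null set $\bigcup_g\partial(g\Delta_1)$, and let $g_1,g_2,\dots$ be its visits. Let $\Lambda_j$ be the pointwise Lipschitz constant of $\log u_{g_j}$ at $g_j^{-1}\xi$. With $a=g_j^{-1}g_{j+1}$, near $g_{j+1}^{-1}\xi$ we have
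\[
u_{g_{j+1}}=\big((u_{g_j}-\mu(g_j)\phi)\circ a\big)\cdot\frac{\omega\circ a}{\omega}.
\]
The logarithm of the last factor is $\mathfrak d$-Lipschitz, because $i(\cdot,a^{-1}\eta_0)$ is a positive linear form. Therefore $\Lambda_{j+1}\le\frac1{10}(2\Lambda_j+1/r)+\mathfrak d$. Similarly $\Lambda_1\le C/\phi(\xi)$, and so
\begin{equation}\label{e:lip}
\Lambda_j\le C\big(1+5^{-j}/\phi(\xi)\big).
\end{equation}

Now let $g$ be the $n$-th central visit of an arbitrary $\xi\in\Delta_1$, and suppose that $\phi(\xi)\ge2\cdot5^{-n}$. Take any $\xi'\in g\Delta_1$. Since $g$ is a product of at least $n$ contractions, $d_\Delta(\xi,\xi')\le2r\cdot10^{-n}$, and so $\phi(\xi')\ge5^{-n}$. If $g'$ is an earlier central visit of $\xi$, then $g'^{-1}g$ is a contraction. Thus $g'^{-1}\xi'$ is within $r/5$ of $g'^{-1}\xi\in\Delta_2$, and $g'$ is a visit of $\xi'$. Hence $g$ is at least the $n$-th visit of $\xi'$.

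Applying \eqref{e:lip} to almost every $\xi'$ shows that $\log u_g$ is uniformly Lipschitz on $\Delta_1$. So $\mu(g)\ge u_g(g^{-1}\xi)/C$. As $\phi(g^{-1}\xi)\ge1/2$, this visit multiplies the remainder at $\xi$ by at most $1-1/(2C)$.

Let $n=N_T(\xi)$. If $\phi(\xi)\ge2\cdot5^{-n/2}$, this applies to at least $n/2$ visits. Otherwise $\Phi_T(\xi)\le\phi(\xi)<2\cdot5^{-n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exist}]
By Lemmas \ref{l:visits} and \ref{l:decay}, $\int_\Delta\Phi_T\,d\xi=O(T^{-k})$ for every $k$. Hence $\Phi=\sum_g\mu(g)\,\Phi\circ g^{-1}$ almost everywhere. All the functions $\Phi\circ g^{-1}$ correspond to measures of the same mass. So $\mu$ is a probability measure, $\mu\{t(g)>T\}=O(T^{-k})$, and the normalization $\nu$ of $\phi\,d\xi$ is $\mu$-stationary. In particular, all Teichm\"uller moments of $\mu$ are finite.

Each $g$ in the support of $\mu$ is a contraction, so it has infinite order and has fixed points $\xi_g\in\Delta$ and $\eta_g\in\Delta^*$. It translates along the geodesic joining them, and is therefore pseudo-Anosov. The points $\xi_g$ are not all equal, since otherwise stationarity would make $\nu$ a point mass. As $\Delta\cap\Delta^*=\emptyset$, two elements of the support have different fixed sets. The fixed sets of two pseudo-Anosov elements are either equal or disjoint, so $\mu$ is non-elementary. By uniqueness of the stationary measure, $\nu$ is its harmonic measure.
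\end{proof}

\begin{remark}
The support of this measure does not generate $G$ as a semigroup. Examples which do can be obtained from \cite[Remark 1.3]{ER}, which states that any two regular measures in the Lebesgue class satisfy $\nu_1=\mu'*\nu_2$ for some $\mu'$ with an exponential Teichm\"uller moment. Let $\sigma$ be uniform on a finite symmetric generating set, and take $\nu_1=(\nu_2-\e\,\sigma*\nu_2)/(1-\e)$ with $\e$ small. Then $\nu_2$ is stationary for $\e\sigma+(1-\e)\mu'$, and by Theorem \ref{t:tail} this walk also gives equality in Corollary \ref{c:main}.
\end{remark}

\end{document}
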